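\documentclass[12pt]{amsart}

\usepackage{amsmath,amsthm,amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]

\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]

\newcommand{\E}{\mathbb E}
\newcommand{\cT}{\mathcal T}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cW}{\mathcal W}
\newcommand{\cO}{\mathcal O}

\title[Crossing probabilities in multiply connected domains]
{On chordal and bilateral crossing probabilities in multiply connected domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study crossing probabilities of critical percolation in planar domains of
arbitrary finite connectivity. The crossings join arcs of one boundary
component (chordal) or of two components (bilateral). We show that these
probabilities solve a linear differential system of finite rank on moduli
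space, with algebraic coefficients and regular singularities. Each of them
extends holomorphically to the whole Teichm\"uller space of the Schottky
double, its images under the mapping class group span a finite-dimensional
space, and it satisfies a Fuchsian equation along every algebraic family of
doubles. This carries Cardy's hypergeometric equation, and the modularity of
the rectangle and annulus formulas, over to all connectivities. The proof
combines the null-vector equations of $\mathrm{SLE}_6$ with further equations,
obtained by moving a marked point around the double.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the crossing probabilities of critical site percolation on
the triangular lattice, in a planar domain with finitely many holes, as
functions of the conformal moduli of the domain. For a rectangle the crossing
probability is given by Cardy's formula \cite{Ca92}, proved by Smirnov
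\cite{Sm}. It solves a hypergeometric equation in the cross-ratio. Our aim is
to show that an equation of this kind exists in every connectivity.

Bauer and Friedrich \cite{BF} encoded conformally invariant curves in multiply
connected domains by diffusions on moduli space. They used locality to single
out a diffusion with $\kappa=6$ as the one that should describe percolation.
See \cite{CF} for the further development of this approach, and \cite{La} for a
construction with $\kappa\le4$. Crossing probabilities should be harmonic for
this diffusion. In a rectangle that is an ordinary differential equation. In
the presence of a hole it is a partial differential equation of parabolic type,
which does not by itself reduce to an ordinary one.

For the annulus the partial differential equation was derived by Dub\'edat
\cite{Du04}. Cardy \cite{Ca02,Ca06} predicted that the basic crossing
probabilities are quotients of Dedekind eta functions, and Sun, Xu and Zhuang
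\cite{SXZ} proved this using Liouville quantum gravity. Kleban and Zagier
\cite{KZ} had observed that the rectangle formula has modular properties as
well. For three or more boundary components we know of no formula and no
ordinary differential equation in the literature.

Let the domain have $g+1\ge3$ boundary components. Colour each hole black or
white, except that two of the components may be divided by $N\ge0$ marked
points into arcs of alternating colours. Let $P$ be the scaling limit of the
probability of any pattern of connections between these arcs. One example is
the left-right crossing of a rectangle by a path that avoids $g$ obstacles.
Another is the connection of two holes by a path that avoids the others. The
Schottky double of the domain is a curve of genus $g$ with $N$ marked points,
so $P$ is a function on a real slice of the Teichm\"uller space $\cT_{g,N}$. We
prove in Theorem \ref{T:main} that
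\begin{itemize}
\item $P$ extends holomorphically to all of $\cT_{g,N}$;
\item its translates under the mapping class group span a finite-dimensional
space;
\item at every degeneration of the curve it has a convergent expansion in
powers and logarithms.
\end{itemize}
Thus $P$ is a component of a vector-valued modular function of genus $g$, and
it satisfies a Fuchsian equation along every algebraic curve in moduli space.
We do not obtain a closed formula, and we do not compute the rank.

There are two families of equations. In Theorem \ref{T:null} we derive the
null-vector equations in multiply connected domains from those in polygons. If
there are enough marked points, they express every derivative in the moduli
through derivatives in the marked points. In Theorem \ref{T:hol} we continue
the probabilities analytically in one marked point over the entire double. The
monodromy is given by the Kauffman bracket at a sixth root of unity, and we show
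that it has finite rank. Since the double is compact, this gives an ordinary
differential equation in each marked point. In Section \ref{S:main} we combine
the two families.

Several ingredients come from elsewhere. Our discrete Cauchy--Riemann relation
is Smirnov's, in the loop formulation of Khristoforov and Smirnov \cite{KS}; we
read it as a skein relation. The transparency of Chebyshev polynomials at roots
of unity is due to Bonahon and Wong \cite{BW}, see also \cite{Le}. The
leading-term argument of Lemma \ref{L:finite} follows Abdiel and Frohman
\cite{AF}. Null-vector equations on Teichm\"uller space appear in \cite{FK} and
\cite{Du15}.

We close with the physical context. Friedan and Shenker \cite{FS} proposed that
a conformal field theory is described by flat bundles over moduli space. For
rational theories these have finite rank, finite monodromy leads to
differential equations \cite{MMS}, and boundary correlators are described by a
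thickened surface bounded by the double \cite{FFFS}. Percolation is not a
rational theory. Our result shows that its chordal and bilateral crossing
probabilities nevertheless have this structure, and derives it from the
lattice.

\section{Chordal and bilateral crossings}\label{S:setup}

\subsection{Loop configurations}
Throughout, $D$ is a bounded domain with smooth boundary components
$C_0,\dots,C_g$, listed in any order, and $g\ge2$. We mark an even number of
distinct boundary points $x=(x_1,\dots,x_N)$. Each marked domain comes with an
isotopy class of identifications with a reference domain, preserving the
orientation and the outer boundary.

Approximate $D$ by a union of hexagons of the honeycomb lattice of mesh
$\delta$, and approximate points by midpoints of edges. Fix an even number of
midpoints, the \emph{defects}. A \emph{configuration} is a set $\omega$ of
half-edges with odd degree at the defects and even degree at all other
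midpoints and vertices. It consists of disjoint loops and of arcs that pair the
defects. We choose $\omega$ uniformly. Taking the symmetric difference with a
fixed lattice path moves a defect, or creates two, and preserves uniformity.

Two configurations with the same defects differ by the boundary of a set of
faces, where each hole counts as one face. So $\omega$ is a function of
independent fair coins, one for each face. In a simply connected region without
defects, it is the set of interfaces of critical site percolation.

We say that $k$ \emph{strands} cross an annulus if $\omega$ contains $k$
disjoint arcs joining its two circles. If $k$ is maximal, the circles can be
separated in $D$ by a curve that meets $\omega$ exactly $k$ times. We use three
standard estimates for an annulus with radii $r<\rho$ and small $\delta$; see
\cite{No} for the first two and \cite{Ai} for the third.
\begin{itemize}
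\item[(E1)] A path of one colour crosses with probability at most
$C(r/\rho)^c$.
\item[(E2)] Three paths of alternating colours cross within a half-annulus with
probability at most $C(r/\rho)^2$.
\item[(E3)] If $\rho=2r$, then $k$ strands cross with probability at most
$Ce^{-ck^2}$.
\end{itemize}
Estimate (E3) persists near $\partial D$, since $k$ strands enclose $k-1$
alternating paths of hexagons. It persists around a defect, by covering the
annulus with smaller ones.

Two consequences will be needed. At a point of a smooth curve, (E2) up to
radius $\sqrt r$ and (E1) beyond give
\begin{equation}\label{E:three}
\mathbb P(\text{three alternating paths cross on one side of the curve})
\le Cr(\sqrt r/\rho)^c .
\end{equation}
If the centre is the only defect in the disc of radius $\rho$, then
\begin{equation}\label{E:one}
\mathbb P(\text{more than one strand crosses})\le C(r/\rho)^c .
\end{equation}
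Indeed, the number of strands is odd. Reveal the arc from the defect until it
leaves the disc. Two further strands would enclose a path of unrevealed
hexagons of one colour, and (E1) applies.

When the defects are the points $x$, the \emph{diagram} of $\omega$ is its
isotopy class in $D$ after the contractible loops are deleted. Let
$P^\delta_L(D,x)$ be the probability that the diagram is $L$.

\begin{lemma}\label{L:cont}
If $(D',x')$ tends smoothly to $(D,x)$, then
\[
\limsup_{\delta\to0}|P_L^\delta(D',x')-P_L^\delta(D,x)|\longrightarrow0 .
\]
\end{lemma}

\begin{proof}
Suppose the boundaries and marked points are within distance $r$, and fix
$\rho\gg r$. Outside the $2\rho$-neighbourhoods of the marked points, pass from
one domain to the other in $O(1/r)$ steps. Each step alters the domain in a
disc of radius $O(r)$ and keeps all other colours. It preserves the diagram if
at most two strands run from that disc to distance $\rho$. Four strands enclose
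three alternating paths, so by \eqref{E:three} the total probability of a
change tends to zero with $r$. By \eqref{E:one}, the remaining alterations near
the marked points change the diagram with probability $O(\rho^c)$.
\end{proof}

The next lemma allows one defect $z$ to be anywhere in $\overline D$. Let
$\sigma$ be a smooth simple curve in $\overline D$, either closed or with its
ends in $\partial D\cup\{z\}$. Let $i(\omega,\sigma)$ be the least number of
crossings of $\omega$ with a curve isotopic to $\sigma$ in $D\setminus\{z\}$,
with the ends fixed.

\begin{lemma}\label{L:cross}
If the defects have mutual distances at least $d\in(0,1)$, then for every $b>1$
\[
\E\, b^{\,i(\omega,\sigma)}\le Cd^{-R}
\]
for small $\delta$. The constants $C$ and $R$ are uniform over compact smooth
families of $D$ and $\sigma$.
\end{lemma}

\begin{proof}
Contractible loops do not surround $z$ and may be deleted. Since homotopy and
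isotopy give the same intersection numbers for simple curves, it suffices to
find a path homotopic to $\sigma$ with few crossings. If $\sigma$ does not end
at $z$, push it out of a disc about $z$ of radius comparable to $d$. Cut it into
$O(1+\log(1/d))$ pieces, each inside a small disc $B$. We can arrange that the
discs $3B$ have bounded overlap, that overlapping discs have comparable radii,
and that $3B$ contains no defect other than its centre. The disc centred at $z$
is used only for a piece that ends at $z$.

The set $2B\cap D$ is simply connected, and $\omega$ meets it in disjoint arcs.
So the piece can be replaced by a path that crosses only the arcs separating
its two ends, each once. These arcs meet $B$, so their number is at most the
number $n_B$ of strands crossing $2B\setminus B$. By (E3), $n_B$ has uniformly
bounded exponential moments of every order. Given the coins of the holes, the
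$n_B$ split into a bounded number of independent families. H\"older's
inequality completes the proof.
\end{proof}

By Lemma \ref{L:cont}, every sequence of meshes has a subsequence along which
all $P^\delta_L(D,x)$ converge to continuous functions $P_L(D,x)$. We fix one,
and ``scaling limit'' refers to it. (One can use \cite{CN,GPS} to dispense with
subsequences, as is done for annuli in \cite{SXZ}. We do not need this.) Only
finitely many diagrams have bounded intersection numbers with a system of arcs
that cuts $D$ into a disc. So Lemma \ref{L:cross} shows that $\sum_LP_L=1$. It
also shows that for a function of $L$ that grows at most exponentially in
finitely many intersection numbers, the expectation converges to the
corresponding series in the $P_L$, and that this series converges locally
uniformly.

\subsection{Crossing events}\label{ss:events}
Suppose now that all marked points lie on $C_0\cup C_1$, an even number on
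each. Colour the arcs between them alternately black and white, and give each
unmarked component a single colour. Two arcs are \emph{connected} if they are
joined by a path of their colour, which may use hexagons and pieces of the
boundary. Thus a white hole is an obstacle for black paths. A \emph{crossing
event} is an event determined by which arcs of $C_0\cup C_1$ are connected; an
unmarked component counts as one arc. It is chordal if it involves only $C_0$,
and bilateral otherwise.

Fill in $C_2,\dots,C_g$ on the sphere. A diagram $L$ then becomes a diagram in
an annulus. Its \emph{type} records the arcs up to Dehn twists of the annulus,
and whether there is a non-contractible loop. There are finitely many types,
and the type determines all crossing events.

Given the colours on $C_0$, the other boundary colours are uniform under our
measure. They are determined by the class $[L]\in H_1(\overline D,x;\mathbb
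Z/2)$. So the scaling limit of a crossing probability with prescribed boundary
colours has the form
\begin{equation}\label{E:weight}
P^\varphi=\sum_L\varphi(L)P_L,\qquad
\varphi(L)=\chi([L])\,\psi(\operatorname{type}L),
\end{equation}
where $\psi$ is an indicator and $\chi$ is $2^g$ times an indicator. For
arbitrary functions $\chi$ and $\psi$ we call $\varphi$ a \emph{weight}.

\subsection{The Schottky double}
Let $X$ be the double of $D$. It consists of an upper sheet $D$ and a lower
sheet with the conjugate complex structure, and has genus $g$. The conformal
classes of marked domains form a connected real-analytic submanifold
$\cR\subset\cT_{g,N}$, which is totally real and of maximal dimension. We write
$\cM_{g,N}$ for the moduli space and $\overline\cM_{g,N}$ for its
compactification by stable curves, see \cite{ACG}.

The differential of a function $f$ on $\cR$, or of a holomorphic function on
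$\cT_{g,N}$, is a quadratic differential $Q$ on $X$ with at most simple poles at
the marked points. We normalize the pairing with Beltrami differentials by
\begin{equation}\label{E:pair}
df(\mu)=-\frac1\pi\iint_X\mu\,Q .
\end{equation}
Take a local coordinate $\xi$ centred at $x_i$, and let $\partial_i$ be the
derivative in the position of $x_i$ on the fixed curve. We say that $f$
satisfies the \emph{null-vector equations} if, for every $i$,
\begin{equation}\label{E:null}
Q=\Big(\frac{\partial_if}{\xi}+\frac32\,\partial_i^2f+O(\xi)\Big)\,d\xi^2 .
\end{equation}
The polar term is automatic. The constant term gives a linear second-order
equation for $f$. It does not depend on the coordinate: the substitution
$\xi=\eta+b\eta^2+\cdots$ adds $3b\,\partial_if$ to the constant term of $Q$
and $2b\,\partial_if$ to $\partial_i^2f$.

\section{Motion of moduli}\label{S:moduli}

\subsection{Simply connected case}
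A polygon is a simply connected domain with locally connected boundary and an
even number of distinct marked prime ends, its vertices. With alternating
boundary colours, the interfaces pair the vertices. We use the following known
result, see \cite[Theorem B.1]{LPW} and the earlier work \cite{Sm,CN,Du06}.
Suppose lattice polygons converge to a polygon $\Omega$ in the Carath\'eodory
sense, and their vertices are not hidden in thin fjords (close-Carath\'eodory
convergence). Then the probability of a pairing $\alpha$ converges to a
conformal invariant $Z_\alpha(\Omega)$. In the upper half-plane, $Z_\alpha$ is a
smooth function of the vertices $v_j$ and
\[
3\,\partial_i^2Z_\alpha+\sum_{j\ne i}\frac{2}{v_j-v_i}\,\partial_jZ_\alpha=0 .
\]
The differential of $Z_\alpha$ is
\[
Q_\alpha(z)\,dz^2=\sum_j\frac{\partial_jZ_\alpha}{z-v_j}\,dz^2 ,
\]
so these are exactly the equations \eqref{E:null}.

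Let $u$ be a real point at distance $\rho$ from the vertices. A half-disc of
radius $r$ at $u$ is removed by the map $z+r^2/(z-u)$. This changes $Z_\alpha$
by $-r^2Q_\alpha(u)+o(r^2)$. The pairing can change only if four strands run
from the half-disc to distance $\rho$. So (E2) gives
\begin{equation}\label{E:Qreal}
|Q_\alpha(u)|\le C\rho^{-2},
\end{equation}
whatever the number of vertices.

\subsection{Multiply connected case}
A \emph{patch} is a simply connected, relatively open set
$U\subset\overline D$ that is bounded inside $D$ by finitely many disjoint smooth
crosscuts. These are transversal to $\partial D$ and avoid the marked points.
Let $U'$ be a slightly larger patch containing the same marked points.

Reveal $\omega$ outside $U'$. Then follow each strand that enters $U'$ until it
reaches $U$ or leaves $U'$. The unrevealed component that contains $U$ is a
lattice polygon $\Omega$. Its vertices are the marked points in $U$ and some
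number $k$ of tips on the crosscuts of $U$. Given what was revealed, the
configuration in $\Omega$ is percolation with alternating boundary colours. The
other unrevealed components contain only contractible loops. So the diagram
equals $L$ exactly when the pairing in $\Omega$ belongs to a set $\Lambda$
determined by what was revealed.

By (E3), $k$ has uniformly bounded exponential moments of every order. Two
nearby tips force three alternating paths on one side of a crosscut. By
\eqref{E:three} and (E1), the tips therefore stay apart from each other and from
$\partial D$, in probability, as $\delta\to0$. They are accessible from $U$, and
the revealed strands are tight as curves \cite{AB}. So along a further
subsequence $(\Omega,\Lambda)$ converges in law, in the sense required above.

Let $\Phi$ be a small smooth deformation of $(\overline D,x)$ that is the
identity outside a compact subset of $U$. It does not affect what was revealed,
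and we obtain
\begin{equation}\label{E:mix}
P_L(\Phi(D,x))=\E\sum_{\alpha\in\Lambda}Z_\alpha(\Phi(\Omega)).
\end{equation}
To differentiate this we need a bound on the differential $Q_\alpha$ of
$\Omega$.

\begin{lemma}\label{L:Q}
For every compact $J\subset U$ there is a constant $C$, locally uniform in
$(D,x)$, such that
\[
|Q_\alpha(z)|\le C^{k+1}\Big(1+\sum_j|z-x_j|^{-1}\Big),\qquad z\in J .
\]
\end{lemma}

\begin{proof}
Map $\Omega$ onto the unit disc, normalizing at a fixed interior point of $U$.
By reflection these maps extend to univalent maps of the double of $U$. Since
$\Omega$ lies between $U$ and $U'$, they form a compact family. So their
distortion on $J$ is bounded, and the image of $J$ stays away from the images of
the tips.

In the disc, $Q_\alpha=h(z)/\prod_j(z-v_j)$ with $h$ a polynomial of degree at
most $k+N$. Fix a closed arc of $U\cap\partial D$ without marked points. On its
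image, which has length bounded below, \eqref{E:Qreal} gives $|h|\le C2^{k+N}$.
Lagrange interpolation then gives $|h|\le C^{k+1}$ on the disc, with a larger
$C$.
\end{proof}

There are at most $2^{k+N}$ pairings. Hence
$Q^U=\E\sum_{\alpha\in\Lambda}Q_\alpha$ is a quadratic differential on the
double of $U$, with at most simple poles at the marked points. Along a smooth
family $\Phi_s$ we may differentiate \eqref{E:mix} under the expectation. If
$\mu$ is the infinitesimal Beltrami differential, extended by symmetry, then
\begin{equation}\label{E:var}
\frac{d}{ds}P_L=-\frac1\pi\iint_X\mu\,Q^U .
\end{equation}
By Cauchy's formula, Lemma \ref{L:Q} also bounds the Laurent coefficients of
$Q_\alpha$ at $x_i\in U$, and hence $\partial_iZ_\alpha$ and
$\partial_i^2Z_\alpha$. So $P_L$ is twice differentiable in $x_i$, and $Q^U$ has
the expansion \eqref{E:null} with $f=P_L$.

By Stokes' formula, the derivatives \eqref{E:var} determine $Q^U$ on
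$U\cap\partial D$. Take $g$ disjoint crosscuts that make $D$ simply connected.
Let $U_0$ be the complement of thin strips along them, and let $U_1,\dots,U_g$
be wider strips. Every component of an overlap contains an arc of $\partial D$.
So the $Q^{U_j}$ fit together to a single quadratic differential $Q$ on $X$.

This differential depends continuously on $(D,x)$. Indeed, the polygons that
arise from nearby domains form a tight family, and the bounds above are
uniform. So the derivatives \eqref{E:var} are equicontinuous in $s$. As $P_L$ is
continuous, they are continuous in $(D,x)$, and the $Q$ form a normal family.

Any smooth family of marked domains can now be handled. Write its boundaries as
graphs over $\partial D$ and use a partition of unity subordinate to the $U_j$.
This exhibits the family as the diagonal of a family with $g+1$ parameters, each
acting in one patch. The partial derivatives are continuous, so \eqref{E:var}
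holds for the given family, with $Q$ in place of $Q^U$.

Finally, let $h:D\to D'$ be conformal and respect the markings. Extend it to a
diffeomorphism of the plane that is the identity near infinity, with Beltrami
coefficient $\nu$. The normalized solutions for $s\nu$, $0\le s\le1$, join $D$
to $D'$ through smooth conformal images of $D$. Along this family $\mu=0$, so
$P_L$ is constant. We have proved the following.

\begin{theorem}[Null-vector equations]\label{T:null}
For every diagram $L$, the probability $P_L$ is a $C^1$ function on $\cR$. It is
twice differentiable in each marked point and satisfies \eqref{E:null}.
\end{theorem}

\section{Motion of a marked point on the double}\label{S:point}

\subsection{The Kauffman bracket}
Set $A=e^{-i\pi/3}$, so that
\[
A+A^{-1}=1,\qquad -A^2-A^{-2}=1,\qquad -A^3=1 .
\]
A \emph{tangle} in an oriented $3$-manifold is an isotopy class of embedded
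loops and arcs, with prescribed ends on the boundary. We consider linear
combinations of tangles modulo the Kauffman relations. A trivial loop may be
deleted, and
\begin{equation}\label{E:skein}
\text{crossing}=A\cdot(\text{left smoothing})
+A^{-1}\cdot(\text{right smoothing}).
\end{equation}
In the left smoothing, a traveller arriving along the upper strand turns left.
No framing is needed, since $-A^3=1$. In a thickened surface with the ends over
its boundary, the diagrams form a basis of the quotient \cite{Ka,Pr}. In a ball
with two ends, every tangle equals the trivial arc, because $A+A^{-1}=1$.

Let $H$ be $\overline D\times[-1,1]$ with the vertical segments over
$\partial D$ collapsed to points. This is a handlebody with $\partial H=X$. By
\eqref{E:skein}, a weight $\varphi$ extends to a linear functional on tangles in
$H$ with ends $x$.

For a framed knot $\gamma$ and a polynomial $p$, let $p(\gamma)$ be the
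combination in which $\gamma^j$ means $j$ parallel copies. Let $T_n$ be the
Chebyshev polynomial with $T_n(v+v^{-1})=v^n+v^{-n}$.

\begin{lemma}\label{L:poly}
There is a monic polynomial $p$ such that $\varphi(p(\gamma)\cup\tau)=0$ for
every weight $\varphi$, every tangle $\tau$ in $H$ with ends $x$, and every
framed knot $\gamma$ disjoint from $\tau$.
\end{lemma}

\begin{proof}
Smoothing preserves homology modulo $2$, and by linearity we may assume that
$\chi$ in \eqref{E:weight} is a character. Filling in $C_2,\dots,C_g$ embeds $H$
in a thickened annulus. Let $a$ be the operator that lays the core loop of this
annulus on top of a tangle.

The operator $a$ commutes with the Dehn twist. On a diagram in which no arc
joins $C_0$ to $C_1$, it adds a loop. So it acts on the finite-dimensional space
$V$ spanned by the types. Filter $V$ by the number $j$ of arcs from $C_0$ to
$C_1$. For $j=0$ the eigenvalues of $a$ are $0$ and $1$. For $j>0$ only two
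smoothings preserve $j$, and $a$ acts on the graded piece as
$A^jv+A^{-j}v^{-1}$. Here $v$ shifts the $j$ arcs by one step, so $v^j=1$. Thus
every eigenvalue is twice the cosine of a rational multiple of $\pi$. The
eigenvalues of all the operators $\pm T_n(a)$ therefore lie in one finite set,
and one monic polynomial $q$ annihilates all these operators on $V$.

Next, $T_3(\gamma)$ can be passed through any other strand. It suffices to check
this in a thickened annulus around $\gamma$ that is crossed by a single arc. Let
$v$ add one turn to the arc. A loop above the arc acts as $Av+A^{-1}v^{-1}$, and
a loop below acts as $A^{-1}v+Av^{-1}$. In both cases $T_3$ gives
$-v^3-v^{-3}$.

So we may move $T_3(\gamma)$ above everything else, where it becomes a
polynomial in $a$. By \cite{BW}, applying $T_3$ to every component defines an
algebra homomorphism from the skein algebra of a surface with parameter $-1$ to
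the one with parameter $A$. With parameter $-1$, crossing changes and framings
have no effect, and a knot that winds $n$ times around the annulus equals
$-T_n(-a)$. Hence $T_3(\gamma)$ acts as $\pm T_{3n}(a)$. Since $T_3$ is odd, it
also multiplies $\chi$ by the sign $\chi([\gamma])$. Applying this to parallel
copies of $\gamma$ one at a time, we see that $p=q\circ T_3$ has the required
property.
\end{proof}

\subsection{A local system of finite rank}
Let $z$ and $y$ be two $N$-tuples of distinct points of $X$. Consider tangles in
$X\times[0,1]$ with ends $z$ on $X\times\{0\}$ and $y$ on $X\times\{1\}$. Let
$\cW(z,y)$ be their span modulo the Kauffman relations and all relations
$p(\gamma)\cup\tau=0$. This definition is topological and does not refer to $H$.
So $\cW$ is a local system over any family of triples $(X,z,y)$.

\begin{lemma}\label{L:finite}
The space $\cW(z,y)$ is finite-dimensional.
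\end{lemma}

\begin{proof}
Let $X'$ be $X$ minus a small open disc. Slide the $2N$ ends to distinct points
over $\partial X'$, and push each tangle off the cylinder over the disc. This
shows that $\cW$ is spanned by diagrams in $X'$.

View $X'$ as a thickened trivalent graph with one leg for each end. A diagram
can be drawn so that no strand turns back along an edge. It is then determined
by the vector $s$ of the numbers of strands passing the corners of the vertices.
The vectors that occur are the non-negative integer vectors that match along
the edges and put one strand on each leg. Write $[s]$ for the diagram and $|s|$
for the sum of the entries.

Let $\ell=\deg p$. Suppose that there is another such vector $s'$ with $s'\le s$
in each entry and $s'\equiv s$ modulo $\ell$. Then $(s-s')/\ell$ is the vector
of a nonempty family of loops. Let $\gamma$ be one of them, with vector $c$, and
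lay $\gamma^\ell$ on top of $[s-\ell c]$. At each vertex of the graph the two
layers can be interleaved without crossings. Along each edge they then form a
braid. By \eqref{E:skein}, a braid is a power of $A$ times the trivial braid,
plus terms in which a strand turns back. Hence
\[
0=p(\gamma)\cup[s-\ell c]=A^j[s]+\text{terms $[s'']$ with }|s''|<|s|
\]
for some integer $j$. So $\cW$ is spanned by those $[s]$ for which $s$ is
minimal in its congruence class. By Dickson's lemma there are finitely many.
\end{proof}

Let $\cE$ be the flat bundle dual to $\cW$. By a \emph{flat coordinate} of a
section of $\cE$ we mean its value on a locally constant section of $\cW$.

\subsection{Holomorphic extension}
Fix a weight $\varphi$. Let $y$ be a tuple of boundary points near $x$. Let
$z$ be another such tuple, except that one entry $z_i$ may be anywhere on $X$.
Take a uniform configuration $\omega$ whose defects are the projections of $z$
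to $\overline D$. Place it at level $0$ in $H$, and join the defect to $z_i$ by a
vertical segment. This gives a tangle in $H$ with ends $z$, which we also call
$\omega$. Attaching the collar $X\times[0,1]$ to $H$ gives $H$ again, so we can
set
\[
F^\delta(z)(\tau)=\E\,\varphi(\tau\circ\omega),\qquad\tau\in\cW(z,y).
\]
By Lemma \ref{L:poly}, $F^\delta$ is a section of $\cE$. We study it as a
function of $z_i$.

\emph{Bounds.} Locally, a flat coordinate is obtained by carrying $z_i$ along an
arc $\sigma$ to a fixed boundary point and then attaching a fixed tangle. Smooth
the crossings of the parts of that tangle over the two sheets. We get a fixed
linear combination of stacks with four layers: $\omega$, $\sigma$, a diagram
above, and a diagram below. They are joined by a fixed tangle near $\partial D$.
The layers can be isotoped independently in the punctured domain, so all pairs
can be put in minimal position. A stack with $n$ crossings has
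$|\varphi|\le C2^n$. Here $n$ is at most a constant plus a bounded number of
intersection numbers of the kind treated in Lemma \ref{L:cross}. Therefore
\begin{equation}\label{E:growth}
\E\,|\varphi(\tau\circ\omega)|^2\le Cd^{-R},
\end{equation}
where $d$ is the distance from $z_i$ to the other defects. The constants are
locally uniform in $(D,x)$.

\emph{Continuity.} Move $z_i$ a distance $r$, possibly onto $\partial D$, and
couple the configurations by a symmetric difference along a short path. Suppose
only one strand runs from distance $2r$ to a fixed small distance $\rho$. Then
the two tangles differ only inside a ball in which each has two ends, so they
agree under parallel transport. By \eqref{E:one}, \eqref{E:growth} and the
Cauchy--Schwarz inequality, the $F^\delta$ are asymptotically equicontinuous on
compact subsets of $X\setminus\{z_j:j\ne i\}$.

\emph{Cauchy--Riemann relation.} Let $v$ be an interior vertex, and let
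$m_0,m_1,m_2$ be the adjacent midpoints in counterclockwise order. Fix the
configuration outside the three half-edges at $v$. An odd number of the $m_j$
are reached by strands. For each $j$ there is exactly one completion $\omega_j$
with its defect at $m_j$. Put the ends on the upper sheet, and transport them to
a common point in the face between $m_2$ and $m_0$.

If there is one strand, the three tangles are isotopic. If there are three, then
$\omega_0$ and $\omega_2$ acquire no crossing. In $\omega_1$ the strand arriving
at $m_1$ passes over the arc from $m_0$ to $m_2$. Turning left there gives
$\omega_2$, and turning right gives $\omega_0$. In both cases
$\omega_1=A\omega_2+A^{-1}\omega_0$, that is,
\[
\omega_0+e^{2\pi i/3}\omega_1+e^{4\pi i/3}\omega_2=0 .
\]
Averaging gives $\sum_j(m_j-v)F^\delta(m_j)=0$. Summing over the vertices inside
a small contour of the dual lattice shows that the discrete contour integral of
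$F^\delta$ vanishes. On the lower sheet the strand passes underneath, so $A$ is
replaced by $\bar A$ and we get the conjugate relation.

By Morera's theorem, every subsequential limit is holomorphic on both sheets.
It is continuous across $\partial D$, so it is holomorphic there too. For $z$ on
the boundary near $x$ it equals
\begin{equation}\label{E:F}
F(z)(\tau)=\sum_L\varphi(\tau\circ L)\,P_L(D,z),
\end{equation}
and this determines it. This gives the next theorem.

\begin{theorem}[Extension to the double]\label{T:hol}
For each $i$, the section \eqref{E:F} extends in the variable $z_i$ to a
single-valued holomorphic section of $\cE$ over $X\setminus\{z_j:j\ne i\}$. In
sectors at $z_j$ its flat coordinates are $O(|z_i-z_j|^{-R})$. The exponent $R$
and the bounds on compact sets are locally uniform in the domain and the other
points.
\end{theorem}

\section{Crossing probabilities as modular functions}\label{S:main}

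\subsection{A closed system of equations}
In this subsection and the next we assume $N>4g$. Curves with $N$ marked points
then have no automorphisms. So the triples $(X,z,y)$, with $X$ an arbitrary
smooth complex curve of genus $g$, form a smooth connected variety $Y$. The locus
$y=z$ is a copy of $\cM_{g,N}$. Doubles with $z$ and $y$ on the boundary near $x$
form a totally real submanifold $Y_{\mathbb R}$ of maximal dimension, and
\eqref{E:F} defines $F$ there. Its flat coordinate on the trivial braid is
$P^\varphi$.

We use Deligne's existence theorem \cite{De}. A local system of finite rank on a
smooth variety comes from an algebraic vector bundle with a regular connection.
Across any normal crossing divisor the bundle extends so that the connection has
logarithmic poles. Sections whose flat coordinates grow with a given polynomial
order are meromorphic there, with poles of bounded order. By Lemma
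\ref{L:finite}, this applies to $\cE$ on $Y$.

Let $Y\to Y_i$ forget $z_i$. Its fibres compactify to a proper family of curves.
On each fibre, the sections of $\cE$ with poles of a fixed order form a
finite-dimensional space. We take the order large enough for Theorem
\ref{T:hol}. By coherence of direct images and generic base change, there are
algebraic sections $e_1,\dots,e_n$, defined over a nonempty Zariski open subset
of $Y_i$, that form a basis of this space on each fibre over that subset. Thus
$F$ has the following two properties.
\begin{itemize}
\item[(a)] For each $i$, on a general fibre of $Y\to Y_i$, the section $F$ is a
linear combination of the corresponding $e_1,\dots,e_n$ with constant
coefficients.
\item[(b)] The flat coordinates of $F$ do not depend on $y$ and satisfy the
null-vector equations in $(X,z)$.
\end{itemize}
On $Y_{\mathbb R}$, property (a) holds on a dense set of fibres by Theorem
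\ref{T:hol}. Property (b) holds in the sense of distributions by Theorem
\ref{T:null}, because \eqref{E:F} converges locally uniformly.

We also allow certain degenerations. Let $K$ be the dualizing sheaf of a nodal
curve. Call a stable curve $(X_0,x)$ \emph{well marked} if each component carries
more marked points than the degree of $K^2$ on it. Smooth curves are well marked,
since $N>4g-4$. To add the point $(X_0,x,x)$ to $Y$, let $(X,y)$ range over an
\'etale chart of $\overline\cM_{g,N}$ and let $z$ range over tuples of distinct
smooth points of $X$.

Near such a point, or near a point of $Y$, choose algebraic local coordinates
$t_k$ for $(X,y)$ and one coordinate for each $z_i$. We arrange that the nodal
curves are given by $t_1\cdots t_r=0$. Write $\nabla_i$ for the covariant
derivative in $z_i$.

\begin{lemma}\label{L:system}
Let $o$ be a point of $Y$ or a well marked boundary point. There is an integer
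$m$, and a matrix $\Theta$ of $1$-forms regular near $o$ except for logarithmic
poles along the boundary, with the following property. If $F$ satisfies {\rm(a)}
and {\rm(b)}, then in a local frame of $\cE$ the vector
\[
u=\big(\nabla_1^{l_1}\cdots\nabla_N^{l_N}F\big)_{0\le l_1,\dots,l_N<m}
\]
satisfies $du=\Theta u$.
\end{lemma}

\begin{proof}
Let $\cO$ be the local ring at $o$, and fix $i$. Multiplying the $e_j$ by a
function that does not depend on $z_i$, we may assume that they are regular at
$o$. The operator $\nabla_i$ preserves regularity, because $\partial_i$ is
tangent to the boundary. For $l\ge0$ and a regular section $\lambda$ of $\cE^*$,
consider the vector
\[
\big(\langle\lambda,\nabla_i^le_1\rangle,\dots,
\langle\lambda,\nabla_i^le_n\rangle\big)\in\cO^n .
\]
Since $\cO$ is Noetherian, the module generated by these vectors is generated by
those with $l<m$, for some $m$. We may take the same $m$ for all $i$. Hence there
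are regular endomorphisms $a_{il}$ of $\cE$ such that
\begin{equation}\label{E:ode}
\nabla_i^mF=\sum_{l<m}a_{il}\nabla_i^lF
\end{equation}
holds with each $e_j$ in place of $F$. By (a) and continuity it holds for $F$.
Repeated use of \eqref{E:ode} expresses every derivative of $F$ in
$z_1,\dots,z_N$ through $u$, with regular coefficients.

The logarithmic cotangent bundle of $\overline\cM_{g,N}$ has fibre
$H^0(X,K^2(\sum z_i))$, see \cite{ACG}. Send an element $Q$ to its two leading
Laurent coefficients at each $z_i$. The kernel of this map is
$H^0(X,K^2(-\sum z_i))$. It vanishes at $o$, because this line bundle has
negative degree on every component. So the map has a regular left inverse near
$o$. By (b) and \eqref{E:null}, it follows that
\begin{equation}\label{E:heat}
\nabla_{\vartheta_k}F=\sum_i\big(b_{ki}\nabla_i^2+c_{ki}\nabla_i\big)F
\end{equation}
with regular functions $b_{ki}$ and $c_{ki}$. Here
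$\vartheta_k=t_k\partial/\partial t_k$ for $k\le r$, and
$\vartheta_k=\partial/\partial t_k$ otherwise. Differentiating \eqref{E:heat} in
the $z_i$ expresses $\nabla_{\vartheta_k}u$ through $u$. As the connection on
$\cE$ is logarithmic, this is the asserted system.
\end{proof}

\subsection{Analytic continuation}
The proof of Lemma \ref{L:system} applies on $Y_{\mathbb R}$ in the sense of
distributions. The continuity of $\nabla_i^lF$, which is needed for
\eqref{E:ode}, follows from the uniform bounds in Theorem \ref{T:hol} and
Vitali's theorem. A distribution solving $du=\Theta u$ with analytic $\Theta$ is
analytic. So $F$ extends holomorphically to a neighbourhood in $Y$ of each point
of $Y_{\mathbb R}$. In particular, $P^\varphi$ is real-analytic on $\cR$.

Properties (a) and (b) persist under analytic continuation. For (b) this is
clear. Property (a) says that the matrix whose columns list the
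$z_i$-derivatives of $F,e_1,\dots,e_n$ has rank at most $n$. This is a set of
differential equations with rational coefficients.

Now suppose $F$ has been continued along a path in $Y$ until just before a point
$o$. The linear system of Lemma \ref{L:system} has holomorphic coefficients in a
ball about $o$. Integrating it along rays extends $F$ to that ball. So $F$
continues along every path in $Y$. All its branches near $o$ solve the same
system and are determined by $u(o)$, so they span a finite-dimensional space. As
$\cW$ has finite rank, so do the branches of any flat coordinate.

Restrict to $y=z$. We conclude that $P^\varphi$ extends holomorphically to the
universal cover $\cT_{g,N}$ of $\cM_{g,N}$, and that its translates span a
finite-dimensional space. At a well marked boundary point, both $\Theta$ and the
connection have logarithmic poles. By Gronwall's inequality, every branch of
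$P^\varphi$ then has \emph{moderate growth}: in sectors it is bounded by a power
of $|t_1\cdots t_r|^{-1}$.

\subsection{Fusion of marked points}
Let $N\ge0$ now be any even number. Add two adjacent marked points $z,w$ on
$C_0$. Define a weight $\varphi'$ by joining the two new ends along the boundary
and then applying $\varphi$. By (E1), $P^{\varphi'}\to P^\varphi$ as $w\to z$
along the boundary.

Continue $P^{\varphi'}$ in $w$ by Theorem \ref{T:hol}. A full turn of $w$ about
$z$ twists two strands that are then joined, so it has no effect. Thus
$P^{\varphi'}$ is single-valued near $w=z$ and has at most a pole there. Since it
has a finite limit along the boundary, it is holomorphic at $w=z$, with value
$P^\varphi$.

Suppose that $P^{\varphi'}$ is known to be holomorphic on $\cT_{g,N+2}$. The
fibres of $\cT_{g,N+2}\to\cT_{g,N+1}$ are the universal covers of the punctured
curves, and the short boundary arc from $w$ to $z$ selects a cusp in each of
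them. By the identity theorem, $P^{\varphi'}$ is invariant under the turn about
this cusp on every fibre. Its Laurent coefficients at $w=z$ vary holomorphically
over $\cT_{g,N+1}$. On the real locus the negative ones vanish and the constant
one does not depend on $z$, so the same is true everywhere.

The constant coefficient therefore extends $P^\varphi$ to $\cT_{g,N}$, and
\begin{equation}\label{E:mean}
P^\varphi=\frac1{2\pi i}\oint\frac{P^{\varphi'}(z,w)}{w-z}\,dw .
\end{equation}
Here $z$ is any unmarked point of the curve, and the contour is a circle in a
coordinate disc without other marked points. Every mapping class has a
representative that is the identity on this disc. So \eqref{E:mean} expresses
each translate of $P^\varphi$ through a translate of $P^{\varphi'}$. If the latter
span a finite-dimensional space, then so do the former. Downward induction gives
the holomorphic extension and the finite-dimensionality for all $N$.

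Finally, take any stable curve in $\overline\cM_{g,N}$. Choose so many disjoint
coordinate discs on each component that adding a pair $z,w$ in each makes the
curve well marked, with more than $4g$ points. Iterating \eqref{E:mean} writes
each branch of $P^\varphi$ near this curve as an average, over a product of
circles, of a branch with moderate growth. By compactness the average has
moderate growth too.

A multivalued function with moderate growth, whose branches span a
finite-dimensional space, is of Nilsson class \cite{De}. Such a function has the
local form (iii) below, and is a component of a solution of an algebraic system
with regular singularities. On an algebraic curve, the Wronskian of the function
with a basis of its branches gives a Fuchsian equation. We have arrived at our
main result.

\begin{theorem}[Chordal and bilateral crossing probabilities]\label{T:main}
Let $P$ be the scaling limit of the probability of a chordal or bilateral
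crossing event, in domains with $g+1\ge3$ boundary components, $N\ge0$ marked
points and prescribed boundary colours. More generally, let $P=P^\varphi$ for any
weight $\varphi$. Then the following hold.
\begin{itemize}
\item[(i)] $P$ is the restriction to $\cR$ of a holomorphic function on
$\cT_{g,N}$.
\item[(ii)] The translates of this function under the mapping class group span a
finite-dimensional vector space.
\item[(iii)] Near any point of $\overline\cM_{g,N}$, in orbifold coordinates in
which the boundary is $t_1\cdots t_r=0$, every branch of $P$ is a finite sum of
terms
\[
h(t)\prod_{k=1}^r t_k^{\lambda_k}(\log t_k)^{n_k},
\]
with $h$ holomorphic, $\lambda_k\in\mathbb C$, and integers $n_k\ge0$.
\item[(iv)] $P$ is a component of a solution of a linear differential system of
finite rank on $\cM_{g,N}$, with algebraic coefficients and regular
singularities. In a family of smooth marked curves over a smooth algebraic curve
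$S$, it satisfies a Fuchsian equation whose coefficients are rational functions
on $S$.
\end{itemize}
\end{theorem}

\begin{remark}
Take $D$ conformally equivalent to the sphere minus $g+1$ disjoint real
intervals with endpoints $a_1,\dots,a_{2g+2}$. The double is the hyperelliptic
curve $w^2=\prod_j(z-a_j)$. Let $P$ be the probability that a black path joins
two given intervals and avoids the others. By Theorem \ref{T:main}, $P$
satisfies, in each $a_j$, a Fuchsian equation with polynomial coefficients. This
is the counterpart of Cardy's equation in the cross-ratio.
\end{remark}

\end{document}
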